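\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{d}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Homeo}{\mathsf{Homeo}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\gp}[3]{\langle #1,#2\rangle_{#3}}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Hyperbolic spaces and GPS systems for convergence groups]{Hyperbolic spaces and GPS systems for arbitrary convergence groups}
\author{Claude}
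\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every non-elementary convergence group action on a compact metrizable space is the boundary action of a proper action on a locally finite Gromov hyperbolic graph. This answers a question of Kapovich. We also prove that every such action carries a continuous Gromov--Patterson--Sullivan system. For a geometrically finite action, the system can be chosen to have finite critical exponent exactly when the parabolic subgroups have locally subexponential growth, and in that case it can be chosen so that the flow is mixing and the prime orbit theorem holds.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Blayac, Canary, Zhu and Zimmer \cite{BCZZ1,BCZZ2} attach Patterson--Sullivan measures, a flow and a Bowen--Margulis--Sullivan (BMS) measure to a convergence group equipped with a Gromov--Patterson--Sullivan (GPS) system. They prove mixing, equidistribution and counting theorems in that setting. The GPS system is one of their hypotheses. In their examples it comes from a geometry on which the group is already known to act, such as a negatively curved space or a symmetric space of higher rank.

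In this paper we show that the convergence property by itself produces such a geometry. Every convergence action comes from a proper action on a proper Gromov hyperbolic space, and every convergence action carries a continuous GPS system. We then determine which geometrically finite actions satisfy the hypotheses of the counting theorem of \cite{BCZZ2} for some choice of GPS system.

\subsection{Main results}

Throughout, $M$ is a compact metrizable space, and convergence groups are discrete and non-elementary. A group acting properly by isometries on a proper geodesic Gromov hyperbolic space acts on the boundary as a convergence group \cite{Tukia94,Bowditch99}. Our main result is the converse.

\begin{theorem}[see Theorem~\ref{thm:graph} below]\label{thm:intro graph}
Suppose $\Gamma\subset\Homeo(M)$ is a convergence group. Then $\Gamma$ acts by automorphisms on a connected locally finite Gromov hyperbolic graph $X$, freely on the vertices, and there is a $\Gamma$-equivariant homeomorphism $\partial X\to M$.
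\end{theorem}

The group need not be finitely generated, and the action need not be minimal or geometrically finite. Kapovich \cite{Kapovich} asked whether a minimal convergence action always extends to a uniformly quasi-isometric quasi-action on a Gromov hyperbolic space with the given boundary. Theorem~\ref{thm:intro graph} answers this positively, with an isometric action on a proper space. As far as we know, it was previously available only for geometrically finite actions, by the theorems of Bowditch \cite{Bowditch98} and Yaman \cite{Yaman}.

Gehring and Martin \cite{GM} introduced convergence groups as a topological abstraction of uniformly quasiconformal groups. Passing to a visual metric on $\partial X$ shows that the abstraction adds no new actions, provided the metric is allowed to change.

\begin{corollary}\label{cor:intro qm}
Every convergence group $\Gamma\subset\Homeo(M)$ is uniformly quasi-M\"obius for some metric $\varrho$ inducing the topology of $M$. More precisely, each element of $\Gamma$ changes each cross ratio
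$\frac{\varrho(x,y)\varrho(x',y')}{\varrho(x,y')\varrho(x',y)}$
by a factor of at most $256$.
\end{corollary}

Busemann functions and Gromov products on $\partial X$ are defined only up to bounded error, which is not enough for mixing or counting. Let $M^{(2)}$ be the space of pairs of distinct points of $M$. A \emph{continuous GPS system} $(\sigma,\bar\sigma,G)$ consists of two continuous proper cocycles $\sigma,\bar\sigma\colon\Gamma\times M\to\Rb$ and a continuous function $G\colon M^{(2)}\to\Rb$ satisfying the exact identity
\begin{equation}\label{eqn:GPS}
G(\gamma x,\gamma y)-G(x,y)=\bar\sigma(\gamma,x)+\sigma(\gamma,y).
\end{equation}
Such a system determines a magnitude $\norm{\gamma}_\sigma$, a period $\ell_\sigma(\gamma)$ and a critical exponent $\delta_\sigma(\Gamma)$; see Section~\ref{sec:GPS background}. Our second result removes the bounded errors.

\begin{theorem}[see Theorem~\ref{thm:smoothing} below]\label{thm:intro GPS}
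Every convergence group $\Gamma\subset\Homeo(M)$ admits a continuous GPS system $(\sigma,\sigma,G)$. If $X$ is as in Theorem~\ref{thm:intro graph} and $o$ is a vertex, the system can be chosen so that for some $C\geq1$:
\begin{enumerate}
\item $C^{-1}\dist(o,\gamma o)\leq\norm{\gamma}_\sigma\leq\dist(o,\gamma o)+1$ for all $\gamma\in\Gamma$,
\item $G(x,z)\geq\min\{G(x,y),G(y,z)\}-C$ for all distinct $x,y,z\in M$, and
\item $G(x_n,x)\to+\infty$ if and only if $x_n\to x$.
\end{enumerate}
\end{theorem}

Thus $e^{-G}$ is a quasi-metric inducing the topology of $M$, and by \eqref{eqn:GPS} the group preserves its cross ratios exactly. By \cite[Prop.\,10.2]{BCZZ1}, every convergence group also has a geodesic flow: it acts properly discontinuously on $\Lambda(\Gamma)^{(2)}\times\Rb$, commuting with translation in the last factor. Here $\Lambda(\Gamma)$ is the limit set.

Patterson--Sullivan theory requires, in addition, a finite critical exponent. This is a real restriction, and we identify it in the geometrically finite case. A group has \emph{locally subexponential growth} if all of its finitely generated subgroups have subexponential growth.

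\begin{theorem}[see Section~\ref{sec:counting} below]\label{thm:intro counting}
Suppose $\Gamma\subset\Homeo(M)$ is a geometrically finite convergence group with $\Lambda(\Gamma)=M$. The following are equivalent.
\begin{enumerate}
\item Some continuous GPS system for $\Gamma$ has finite critical exponent.
\item Every maximal parabolic subgroup has locally subexponential growth.
\item There is a continuous GPS system $(\sigma,\sigma,G)$ with non-arithmetic length spectrum such that $\delta:=\delta_\sigma(\Gamma)\in(0,+\infty)$ and $\delta_\sigma(P)=0$ for every maximal parabolic subgroup $P$.
\end{enumerate}
For a system as in \textup{(3)}, the BMS measure is finite and mixing, and the number of weak conjugacy classes of loxodromic elements of period at most $R$ is asymptotic to $e^{\delta R}/(\delta R)$.
\end{theorem}

The last sentence is an application of \cite{BCZZ2}; the new assertion is the equivalence. It covers, for example, the action on its Bowditch boundary of the free product of $\mathbb Z$ with a group of intermediate growth, taken relative to the latter.

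\begin{remark}
The graph in Theorem~\ref{thm:intro graph} cannot always have bounded valence, since the system in Theorem~\ref{thm:intro GPS} would then have finite critical exponent. We do not know whether $G$ can always be chosen so that $e^{-G}$ satisfies the exact triangle inequality. We also do not characterize finiteness of the critical exponent for geometrically infinite actions.
\end{remark}

\subsection{Applications to transverse groups and Floyd boundaries}

Transverse subgroups of semisimple Lie groups act on their limit sets in flag manifolds as convergence groups, up to a finite kernel \cite[\S5.1]{KLP}; see \cite[\S10]{BCZZ2} for the terminology. The same holds for a finitely generated group acting on a non-trivial Floyd boundary \cite{Karlsson}. So Theorem~\ref{thm:intro graph} has the following immediate consequence.

\begin{corollary}
Suppose that either
\begin{enumerate}
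\item $\Gamma$ is a non-elementary $\mathsf P_\theta$-transverse subgroup of a semisimple Lie group and $M=\Lambda_\theta(\Gamma)$, or
\item $\Gamma$ is finitely generated and $M$ is a Floyd boundary of $\Gamma$ with at least three points.
\end{enumerate}
Then $\Gamma$ acts properly on a locally finite Gromov hyperbolic graph whose boundary is equivariantly homeomorphic to $M$.
\end{corollary}

For relatively Anosov groups a hyperbolic model is part of the definition, and it is a basic tool in their study; see for instance \cite{RW}. The corollary supplies a model for all transverse groups. We make no claim that its metric is comparable with the Cartan projection.

\subsection{Historical remarks}

Convergence groups on the circle are conjugate to Fuchsian groups, by work of Tukia \cite{Tukia88}, Gabai \cite{Gabai} and Casson--Jungreis \cite{CJ}. For general compacta, Bowditch \cite{Bowditch98} proved that a convergence group acting cocompactly on distinct triples is word hyperbolic, with the given space as its boundary. Yaman \cite{Yaman} proved the corresponding theorem for geometrically finite actions, and Gerasimov \cite{Gerasimov} showed that cocompactness on distinct pairs suffices. Sun \cite{Sun} used Bowditch's construction to show that all non-elementary convergence groups are acylindrically hyperbolic. His action is in general not proper.

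We use Bowditch's method: choose an invariant system of annuli, and measure the distance between two triples by the length of a nested chain of annuli separating them. Section~\ref{sec:graph} is a self-contained version of his argument. Related counts of chains appear in \cite{PSZ}. A system with finitely many orbits only detects conical limit points, and its hyperbolicity constant depends on the system. The new ingredient is Proposition~\ref{prop:annuli}. It gives a system with infinitely many orbits which detects every point, and in which no two annuli cross at all.

For hyperbolic graphs of bounded valence, Mineyev \cite{Mineyev} constructed an invariant metric whose double differences extend continuously to the boundary. For hyperbolic groups one can also use Green metrics \cite{NS}. These constructions rely on averaging over sets of bounded size, which is not available here. We maximize instead, and we destroy the long-range dependence of the maximum by deleting a random set of vertices. This is a form of the regeneration argument familiar from Markov chains.

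The condition $\delta_\sigma(P)<\delta_\sigma(\Gamma)$ goes back to Dal'bo--Otal--Peign\'e \cite{DOP}; see Wen \cite{Wen} for a further finiteness criterion for GPS systems. Summing a local potential along geodesics, as we do in Section~\ref{sec:counting}, is standard in negative curvature \cite{PPS}. Theorem~\ref{thm:intro counting} should be compared with the theorem of Dahmani--Yaman \cite{DY}, in which bounded geometry of a hyperbolic model corresponds to virtually nilpotent parabolic subgroups.

\subsection{Outline of paper}

Section~\ref{sec:background} collects background. In Section~\ref{sec:annuli} we construct the system of annuli, and in Section~\ref{sec:graph} we use it to prove Theorem~\ref{thm:intro graph} and Corollary~\ref{cor:intro qm}. In Section~\ref{sec:GPS} we prove Theorem~\ref{thm:intro GPS}. In Section~\ref{sec:counting} we lengthen cusp excursions and prove Theorem~\ref{thm:intro counting}.

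\section{Background}\label{sec:background}

\subsection{Convergence groups}\label{sec:convergence background}

A subgroup $\Gamma\subset\Homeo(M)$ is a \emph{convergence group} if every sequence of distinct elements has a subsequence $\{\gamma_n\}$ for which there are $a,b\in M$ with $\gamma_n\to a$ locally uniformly on $M\smallsetminus\{b\}$. The points $a$ that arise form the \emph{limit set} $\Lambda(\Gamma)$, and the points $b$ also lie in it. \emph{Non-elementary} means $\#\Lambda(\Gamma)\geq3$.

We use the following facts from \cite{Tukia94,Bowditch99}. The group is countable, contains a non-abelian free subgroup, and acts properly discontinuously on the space of distinct triples. The limit set is perfect. The pairs $(\gamma^-,\gamma^+)$ of repelling and attracting fixed points of loxodromic elements are dense in $\Lambda(\Gamma)^{(2)}$. If $a\neq b$ above, then $\gamma_n$ is eventually loxodromic and $(\gamma_n^-,\gamma_n^+)\to(b,a)$.

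There is a unique compact metrizable topology on $\overline\Gamma:=\Gamma\sqcup M$ which extends the topologies of $\Gamma$ and $M$ and for which $\Gamma$ acts as a convergence group \cite[Prop.\,2.3]{BCZZ1}. In it, the sequence above satisfies $\gamma_n\to a$ and $\gamma_n^{-1}\to b$.

A point $x$ is \emph{conical} if there are $\gamma_n\in\Gamma$ and $a\neq b$ with $\gamma_nx\to a$ and $\gamma_ny\to b$ for all $y\neq x$. A limit point $c$ is \emph{bounded parabolic} if its stabilizer $P$ has no loxodromic element and acts cocompactly on $\Lambda(\Gamma)\smallsetminus\{c\}$. We then call $P$ a \emph{maximal parabolic subgroup}. In this case $P$ accumulates only at $c$, and it acts properly and cocompactly on $(\Gamma\sqcup\Lambda(\Gamma))\smallsetminus\{c\}$ \cite[Lem.\,8.6]{BCZZ2}. The group is \emph{geometrically finite} if each limit point is conical or bounded parabolic. There are then finitely many orbits of bounded parabolic points \cite[Th.\,1B]{Tukia98}.

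\subsection{Hyperbolic spaces}\label{sec:hyperbolic background}

In a metric space put $\gp pqo:=\frac12(\dist(o,p)+\dist(o,q)-\dist(p,q))$. Directly from the definition,
\begin{equation}\label{eqn:base change}
\gp pqz=\dist(o,z)+\gp pqo-\gp pzo-\gp qzo,\qquad \gp oqz=\dist(o,z)-\gp qzo.
\end{equation}
The space is \emph{$\kappa$-hyperbolic} if $\gp pro\geq\min\{\gp pqo,\gp qro\}-\kappa$ for all $o,p,q,r$. Equivalently,
\begin{equation}\label{eqn:four point}
\dist(p,q)+\dist(r,s)\leq\max\{\dist(p,r)+\dist(q,s),\ \dist(p,s)+\dist(q,r)\}+2\kappa
\end{equation}
for all $p,q,r,s$. The boundary consists of the sequences with $\gp{p_n}{p_m}o\to\infty$, where two sequences are identified if $\gp{p_n}{q_n}o\to\infty$. We freely use the approximation of finitely many geodesics by a tree \cite[Ch.\,2]{GH}.

Every hyperbolic metric space embeds isometrically in a geodesic one \cite[Th.\,4.1]{BS}. The standard theory of quasi-isometric embeddings \cite[Ch.\,III.H]{BH} therefore gives the following: if a proper geodesic space is quasi-isometric to a hyperbolic metric space, then it is hyperbolic, and the quasi-isometry induces a homeomorphism of the boundaries.

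Now let $X$ be a connected locally finite $\kappa$-hyperbolic graph with vertex set $V$. Fix $\tau>0$ with $e^{\tau\kappa}\leq2$. For $z\in V$, let $\varrho_z(p,q)$ be the infimum of $\sum_ie^{-\tau\gp{p_{i-1}}{p_i}z}$ over all finite sequences of vertices from $p$ to $q$, with $\varrho_z(p,p)=0$. By Frink's lemma (see \cite{Schroeder}),
\begin{equation}\label{eqn:visual}
\tfrac14e^{-\tau\gp pqz}\leq\varrho_z(p,q)\leq e^{-\tau\gp pqz}\qquad\text{for }p\neq q.
\end{equation}
The completion of $(V,\varrho_z)$ is the compact space $\overline V=V\sqcup\partial X$. These metrics are equivariant under automorphisms of $X$, and $\varrho_{z'}\leq e^{\tau\dist(z,z')}\varrho_z$.

\subsection{GPS systems}\label{sec:GPS background}

A \emph{cocycle} is a function $\sigma\colon\Gamma\times M\to\Rb$ with $\sigma(\gamma\gamma',x)=\sigma(\gamma,\gamma'x)+\sigma(\gamma',x)$. The \emph{period} of a loxodromic element is $\ell_\sigma(\gamma)=\sigma(\gamma,\gamma^+)$. The cocycle is \emph{proper} if $\ell_\sigma(\gamma_n)\to+\infty$ for every sequence of distinct loxodromic elements whose pairs of fixed points stay in a compact subset of $M^{(2)}$.

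If $\sigma$ belongs to a continuous GPS system, it has a \emph{magnitude} $\norm{\cdot}_\sigma\colon\Gamma\to\Rb$. This is a function such that $\sigma(\gamma,x)-\norm\gamma_\sigma$ is bounded as long as $\gamma^{-1}$ and $x$ stay a definite distance apart in $\overline\Gamma$. Moreover, $\sigma(\gamma,c)=0$ if $\gamma$ is parabolic and fixes $c$. See \cite[Prop.\,2.9 and 2.12]{BCZZ2}. For a subgroup $H\subset\Gamma$, the \emph{critical exponent} $\delta_\sigma(H)$ is the abscissa of convergence of $\sum_{\gamma\in H}e^{-s\norm\gamma_\sigma}$.

The length spectrum is \emph{non-arithmetic} if the numbers $\ell_\sigma(\gamma)+\ell_{\bar\sigma}(\gamma)$ generate a dense subgroup of $\Rb$. Two loxodromic elements are \emph{weakly conjugate} if they have equal periods and their ordered pairs of fixed points lie in the same orbit.

\begin{theorem}[{\cite[Th.\,1.1, 1.3 and 1.4]{BCZZ2}}]\label{thm:BCZZ}
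Let $(\sigma,\bar\sigma,G)$ be a continuous GPS system for a geometrically finite convergence group $\Gamma$. Assume that the length spectrum is non-arithmetic, that $\delta:=\delta_\sigma(\Gamma)$ is finite, and that $\delta_\sigma(P)<\delta$ for each maximal parabolic subgroup $P$. Then the BMS measure is finite and mixing, and the number of weak conjugacy classes of loxodromic elements with $\ell_\sigma\leq R$ is asymptotic to $e^{\delta R}/(\delta R)$ as $R\to\infty$.
\end{theorem}

\section{Non-crossing annuli}\label{sec:annuli}

In this section we construct the system of annuli on which everything else rests. Fix a convergence group $\Gamma\subset\Homeo(M)$ and a metric $\dist_M$ on $M$, and assume that $M$ is perfect.

An \emph{annulus} is a pair $A=(A^-,A^+)$ of disjoint non-empty closed subsets of $M$ with $A^-\cup A^+\neq M$. We call $A^\pm$ its \emph{sides} and $\dist_M(A^-,A^+)$ its \emph{width}, and we put $-A:=(A^+,A^-)$. Two annuli \emph{cross} if each side of one meets each side of the other.

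\begin{proposition}\label{prop:annuli}
There is a set $\Ac$ of annuli, invariant under $\Gamma$ and under $A\mapsto-A$, with the following properties.
\begin{enumerate}
\item No two elements of $\Ac$ cross.
\item For each $\epsilon>0$, only finitely many elements of $\Ac$ have both sides of diameter at least $\epsilon$.
\item For each $x\in M$ and each neighborhood $U$ of $x$, there is $A\in\Ac$ with $x\in\interior A^+$ and $M\smallsetminus U\subset A^-$.
\end{enumerate}
\end{proposition}

The idea is to make one side of each annulus so small that no group element can make both sides large at once. The convergence property enters through the next lemma. For $\eta>0$, let $\Gamma_\eta$ be the set of $\gamma\in\Gamma$ for which there are $K,L\subset M$ with
$$
\dist_M(K,L)\geq\eta,\qquad\diam\gamma K\geq\eta,\qquad\diam\gamma L\geq\eta.
$$

\begin{lemma}\label{lem:finite}
Each set $\Gamma_\eta$ is finite.
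\end{lemma}

\begin{proof}
Otherwise there are distinct $\gamma_n\in\Gamma_\eta$, with corresponding sets $K_n$ and $L_n$, which converge to a constant locally uniformly off a point $b$. For each $n$, one of $K_n$ and $L_n$ misses the open ball $B(b,\eta/2)$. The diameter of its image under $\gamma_n$ tends to zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:annuli}]
Fix a decreasing sequence $\eta_k\to0$ with $4\eta_1<\diam M$. Choose $r_k\in(0,\eta_k)$ so small that for every $x\in M$:
\begin{itemize}
\item[(a)] $\diam\gamma\overline B(x,r_k)<\eta_k$ for all $\gamma\in\Gamma_{\eta_k}$, and
\item[(b)] $B(x,2\eta_k)\not\subset\overline B(x,r_k)$.
\end{itemize}
Condition (a) can be met by Lemma~\ref{lem:finite} and uniform continuity. For (b), cover $M$ by finitely many balls of radius $\eta_k$. Each has positive diameter, since $M$ is perfect, and every ball $B(x,2\eta_k)$ contains one of them.

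Choose a finite set $N_k\subset M$ such that the open balls $B(x,r_k)$ with $x\in N_k$ cover $M$. The \emph{basic annuli of level $k$} are
$$
\big(M\smallsetminus B(x,2\eta_k),\ \overline B(x,r_k)\big),\qquad x\in N_k.
$$
They are annuli by (b) and the choice of $\eta_1$, and they have width at least $\eta_k$. Let $\Ac$ consist of all $\pm\gamma A$ with $\gamma\in\Gamma$ and $A$ basic. We claim:
\begin{equation}\label{eqn:small side}
\text{if $A$ is basic of level $k$ and $\gamma\in\Gamma$, then a side of $\gamma A$ has diameter $<\eta_k$.}
\end{equation}
If $\gamma\in\Gamma_{\eta_k}$, this is (a). If not, it follows from the definition of $\Gamma_{\eta_k}$.

(1) Suppose two elements of $\Ac$ cross. After translating, $\gamma A$ crosses $B$, where $A$ and $B$ are basic of levels $k\geq j$. Each side of $\gamma A$ meets both sides of $B$, so it has diameter at least $\eta_j\geq\eta_k$. This contradicts \eqref{eqn:small side}.

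(2) Suppose $A$ is basic of level $k$ and both sides of $\gamma A$ have diameter at least $\epsilon$. Then $\eta_k>\epsilon$ by \eqref{eqn:small side}, which leaves finitely many choices of $A$. Since $A$ has width at least $\epsilon$, the element $\gamma$ lies in the finite set $\Gamma_\epsilon$.

(3) Choose $k$ with $B(x,3\eta_k)\subset U$, and $x'\in N_k$ with $x\in B(x',r_k)$. The basic annulus of level $k$ centered at $x'$ has the required properties.
\end{proof}

\section{The hyperbolic graph}\label{sec:graph}

In this section we prove Theorem~\ref{thm:intro graph}, which we restate.

\begin{theorem}\label{thm:graph}
Every convergence group $\Gamma\subset\Homeo(M)$ acts on a connected locally finite Gromov hyperbolic graph $X$, freely on the vertices, so that $\partial X$ is equivariantly homeomorphic to $M$.
\end{theorem}

Until the last step of the proof, we assume that $M$ is perfect and fix $\Ac$ as in Proposition~\ref{prop:annuli}.

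\subsection{Chains of annuli}

For $A,B\in\Ac$, write $A<B$ if $A^+\cup B^-=M$. In that case $A^-\subset B^-$ and $B^+\subset A^+$. The relation is transitive and irreflexive, and it is reversed by $A\mapsto-A$.

We extend each annulus to $M^3$ by majority: $\wh A^\pm$ is the set of triples with at least two coordinates in $A^\pm$. Then $\wh A^-$ and $\wh A^+$ are disjoint, and $A<B$ implies $\wh A^+\cup\wh B^-=M^3$. Any two majorities share a coordinate. So if $\wh A^s$ meets $\wh B^t$ for signs $s$ and $t$, then $A^s$ meets $B^t$.

For non-empty $K,L\subset M^3$, let $(K|L)$ be the supremum of the lengths $n\geq0$ of chains
$$
A_1<\dots<A_n\quad\text{in $\Ac$ with}\quad K\subset\wh A_1^-\quad\text{and}\quad L\subset\wh A_n^+.
$$
Each $A_i$ in such a chain has $K\subset\wh A_i^-$ and $L\subset\wh A_i^+$. The quantity $(K|L)$ is symmetric and $\Gamma$-invariant, and it does not increase when $K$ or $L$ is enlarged. We write unions by juxtaposition, so that $Kz$ means $K\cup\{z\}$.

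\begin{lemma}\label{lem:chains}
For non-empty $K,L\subset M^3$ and $a,b,c,d,z\in M^3$:
\begin{enumerate}
\item $(K|L)-1\leq(K|Lz)+(Kz|L)\leq(K|L)+2$, and
\item at least one of $(ab|cd)$ and $(ac|bd)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a chain $A_1<\dots<A_n$ from $K$ to $L$. The indices $j$ with $z\in\wh A_j^+$ form an initial segment $\{1,\dots,i\}$, possibly empty, and $z\in\wh A_j^-$ for $j\geq i+2$. This gives the first inequality.

For the second, take chains $A_1<\dots<A_m$ from $K$ to $Lz$ and $B_1<\dots<B_n$ from $Kz$ to $L$. Since $m,n\leq(K|L)$, we may assume $m,n\geq2$. It suffices to show that $A_{m-1}<B_2$, since we can then join the chains after dropping $A_m$ and $B_1$. If this fails, there is a point outside $A_{m-1}^+\cup B_2^-$, and it lies in $A_m^-\cap B_1^+$. Also
$$
K\subset\wh A_m^-\cap\wh B_1^-,\qquad L\subset\wh A_m^+\cap\wh B_1^+,\qquad z\in\wh A_m^+\cap\wh B_1^-.
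$$
So $A_m$ and $B_1$ cross, which is impossible.

(2) An annulus separating $ab$ from $cd$ would cross an annulus separating $ac$ from $bd$.
\end{proof}

\subsection{The space of triples}

Let $\Theta\subset M^3$ be the open set of triples with distinct coordinates. For $a,b\in\Theta$, the number $(a|b)$ is finite by Proposition~\ref{prop:annuli}(2). Lemma~\ref{lem:chains}(1) gives $(a|b)\leq(a|z)+(z|b)+1$. Hence
$$
\dist_\Theta(a,b):=(a|b)+1\quad\text{for }a\neq b,\qquad\dist_\Theta(a,a):=0,
$$
is a $\Gamma$-invariant metric on $\Theta$. Topological terms applied to $\Theta$ always refer to the topology inherited from $M^3$. We will prove three lemmas.

\begin{lemma}\label{lem:hyperbolic}
The metric $\dist_\Theta$ is hyperbolic, and $\gp abo-(o|ab)$ is uniformly bounded for $o,a,b\in\Theta$.
\end{lemma}

\begin{lemma}\label{lem:paths}
There is $C_0$ such that any $a,b\in\Theta$ are joined by a sequence in $\Theta$ with at most $\dist_\Theta(a,b)$ steps, each of length at most $C_0$.
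\end{lemma}

\begin{lemma}\label{lem:topology}
\
\begin{enumerate}
\item Each $a\in\Theta$ has a neighborhood on which $\dist_\Theta(a,\cdot)\leq1$.
\item Bounded subsets of $(\Theta,\dist_\Theta)$ are relatively compact in $\Theta$.
\item The boundary of $(\Theta,\dist_\Theta)$ is equivariantly homeomorphic to $M$.
\end{enumerate}
\end{lemma}

We first deduce the theorem and its corollary from these lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Exhaust $\Theta$ by compact sets $\varnothing=K_0,K_1,K_2,\dots$ with $K_j\subset\interior K_{j+1}$. The sets $K_j':=K_j\smallsetminus\Gamma\cdot\interior K_{j-1}$ are compact, and every orbit meets one of them. By Lemma~\ref{lem:topology}(1) there is a finite set $S_j\subset K'_j$ which is $1$-dense in $K_j'$. Put
$$
V:=\Gamma\times\bigcup_jS_j,\qquad\iota\colon V\to\Theta,\quad\iota(\gamma,a)=\gamma a.
$$
Then $\Gamma$ acts freely on $V$, the map $\iota$ is equivariant, and $\iota(V)$ is $1$-dense.

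A bounded set lies in some $\interior K_j$ by Lemma~\ref{lem:topology}(2), so it misses $\Gamma S_i$ for all $i>j$. Since $\Gamma$ acts properly discontinuously on $\Theta$, bounded sets have finite preimage under $\iota$.

Let $X$ be the graph on $V$ in which distinct vertices $v,v'$ are adjacent when $\dist_\Theta(\iota v,\iota v')\leq C_0+2$. It is locally finite. By Lemma~\ref{lem:paths} it is connected, and its path metric satisfies
$$
\dist(v,v')-1\leq\dist_\Theta(\iota v,\iota v')\leq(C_0+2)\dist(v,v').
$$
So $\iota$ is an equivariant quasi-isometry. By Lemmas~\ref{lem:hyperbolic} and~\ref{lem:topology}(3) and Section~\ref{sec:hyperbolic background}, the graph $X$ is hyperbolic with boundary $M$.

Finally, suppose $M$ is not perfect. Form $M'$ from $M\times[0,1]$ by collapsing each segment $\{x\}\times[0,1]$ with $x\in\Lambda(\Gamma)$ to a point. This space is compact, metrizable and perfect, and $\Gamma$ acts on it through the first factor. Attracting and repelling points of sequences in $\Gamma$ lie in $\Lambda(\Gamma)$, over which the fibers of $M'\to M$ are points. So the action on $M'$ is a convergence action, and we obtain a graph $X'$ with boundary $M'$. The union of the geodesic lines of $X'$ with both endpoints in $M=M\times\{0\}$ is invariant and quasiconvex. The subgraph spanned by a large neighborhood of this union is connected and quasi-isometrically embedded, and its boundary is $M$. We take it as $X$.
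\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro qm}]
Fix a vertex $o$ and let $\varrho:=\varrho_o$. The quantity $\gp pqz+\gp{p'}{q'}z-\gp p{q'}z-\gp{p'}qz$ does not depend on $z$. So by \eqref{eqn:visual}, the cross ratios of four distinct vertices with respect to $\varrho_o$ and $\varrho_{\gamma^{-1}o}$ differ by a factor of at most $16^2$. This bound passes to the boundary by continuity, and $\varrho_o(\gamma x,\gamma y)=\varrho_{\gamma^{-1}o}(x,y)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:hyperbolic}}

Write $\approx$ for equality up to a universal additive constant. Lemma~\ref{lem:chains}(1) gives
$$
(o|a)\approx(o|ab)+(ob|a),\quad(o|b)\approx(o|ab)+(oa|b),\quad(a|b)\approx(ob|a)+(oa|b).
$$
Hence $\gp abo\approx(o|ab)$. The same lemma gives
$$
(o|ab)\leq(o|abc)+(oc|ab)+1,\qquad(o|bc)\leq(o|abc)+(oa|bc)+1.
$$
By Lemma~\ref{lem:chains}(2), one of $(oc|ab)$ and $(oa|bc)$ is zero. Therefore
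$$
\min\{(o|ab),(o|bc)\}\leq(o|abc)+1\leq(o|ac)+1,
$$
and $\dist_\Theta$ is hyperbolic. \qed

\subsection{Proof of Lemma~\ref{lem:paths}}

Let $n:=(a|b)$. If $n\leq2$, at most one step is needed. Otherwise fix a chain $A_1<\dots<A_n$ from $a$ to $b$, and points $x\in A_1^-$ and $y\in A_n^+$. For $2\leq i\leq n-1$, choose $z_i\notin A_i^-\cup A_i^+$ and put $c_i:=(x,y,z_i)\in\Theta$. We have $z_i\in A_j^+$ for $j<i$ and $z_i\in A_j^-$ for $j>i$. Hence
$$
(a|c_ib)\geq i-1\qquad\text{and}\qquad(ac_i|b)\geq n-i.
$$
These two numbers sum to at most $n+2$. So they are at most $i+2$ and $n-i+3$ respectively.

We claim that $(ab|c_i)=0$. Otherwise there is $B\in\Ac$ with $a,b\in\wh B^-$ and with two of $x,y,z_i$ in $B^+$. Then $B^-$ meets both sides of every $A_j$. Since $z_i\in A_1^+\cap A_n^-$, the set $B^+$ meets both sides of $A_1$ or both sides of $A_n$. This contradicts Proposition~\ref{prop:annuli}(1).

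Lemma~\ref{lem:chains}(1) now gives
$$
\dist_\Theta(a,c_i)\leq i+4\qquad\text{and}\qquad\dist_\Theta(c_i,b)\leq n-i+5.
$$
Since $\dist_\Theta(a,b)=n+1$, inequality \eqref{eqn:four point} yields $\dist_\Theta(c_i,c_{i+1})\leq9+2\kappa$, where $\kappa$ is a hyperbolicity constant for $\dist_\Theta$. So the sequence $a,c_2,\dots,c_{n-1},b$ has the required properties. \qed

\subsection{Proof of Lemma~\ref{lem:topology}}

(1) Let $s$ be the least distance between two coordinates of $a$. Only finitely many elements of $\Ac$ have both sides of diameter at least $s/2$. Choose $\epsilon\in(0,s/4)$ smaller than all of their widths. Suppose each coordinate of $b$ is within $\epsilon$ of the corresponding coordinate of $a$, and suppose $a\in\wh A^-$ and $b\in\wh A^+$. Then both sides of $A$ have diameter at least $s/2$. Some index $i$ has $a_i\in A^-$ and $b_i\in A^+$, so $A$ has width at most $\epsilon$. This is a contradiction, and hence $(a|b)=0$.

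(2) and (3). For $a_n\in\Theta$ and $x\in M$, write $a_n\to x$ if every neighborhood of $x$ contains at least two coordinates of $a_n$ for all large $n$. Every sequence in $\Theta$ has a subsequence converging either in $\Theta$ or to a point of $M$. Since $M$ is perfect, every point of $M$ is such a limit. Fix $o\in\Theta$, and suppose that $a_n\to x$ and $b_n\to y$.

Suppose first that $x=y$. Apply Proposition~\ref{prop:annuli}(3) to a neighborhood of $x$ containing at most one coordinate of $o$, and then repeatedly to the interior of the last positive side. This gives an infinite chain
\begin{equation}\label{eqn:infinite chain}
A_1<A_2<\cdots\qquad\text{with}\quad o\in\wh A_1^-\quad\text{and}\quad x\in\interior A_i^+\text{ for all }i.
\end{equation}
Hence $(o|a_nb_m)\to\infty$ as $n,m\to\infty$.

Suppose next that $x\neq y$. For large $n$ and $m$, an annulus with $o\in\wh A^-$ and $a_n,b_m\in\wh A^+$ has two coordinates of $o$ in $A^-$, and it has $\diam A^+\geq\dist_M(x,y)/2$. So $(o|a_nb_m)$ is bounded, by Proposition~\ref{prop:annuli}(2).

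The first case, with $b_n=a_n$, proves (2). By (1), Lemma~\ref{lem:hyperbolic} and the two cases, a sequence represents a boundary point exactly when it converges to a point of $M$. Two such sequences represent the same boundary point exactly when they have the same limit. We obtain an equivariant bijection $M\to\partial\Theta$.

If $x'\in\interior A_i^+$ in \eqref{eqn:infinite chain}, then sequences converging to $x$ and to $x'$ eventually lie in $\wh A_i^+$. So the corresponding boundary points have Gromov product at least $i-O(1)$. The bijection is therefore continuous. It is a homeomorphism because $M$ is compact and $\partial\Theta$ is Hausdorff. \qed

\section{Continuous GPS systems}\label{sec:GPS}

In this section we prove Theorem~\ref{thm:intro GPS}. Fix a graph $X$ as in Theorem~\ref{thm:graph}, with vertex set $V$ and hyperbolicity constant $\kappa$. Identify $\partial X$ with $M$, fix $o\in V$, and write $\abs z:=\dist(o,z)$. By uniqueness of the compactification, the map $\gamma\mapsto\gamma o$ identifies $\overline\Gamma$ with $\Gamma o\cup M\subset\overline V$.

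\subsection{Admissible functions}

Let $V'$ be either $V$ or, if $\Lambda(\Gamma)=M$, the orbit $\Gamma o$. In both cases $V'$ is dense in $V'\sqcup M$. For a symmetric function $E\colon V'\times V'\to[0,\infty)$, put
$$
G_E(p,q):=E(o,p)+E(o,q)-E(p,q).
$$
We call $E$ \emph{regular} if $G_E$ extends continuously to
$$
\Omega:=(V'\sqcup M)^2\smallsetminus\{(x,x):x\in M\},
$$
and \emph{admissible} if it is regular and $\Gamma$-invariant. For regularity it suffices that $G_E(p_n,q_n)$ converges whenever $(p_n,q_n)\in V'\times V'$ converges in $\Omega$. Note that $\gp{p_n}{q_n}o$ is bounded along any such sequence.

\begin{lemma}\label{lem:admissible}
Suppose $E$ is admissible and $E(o,\gamma o)\to+\infty$ as $\gamma$ leaves every finite subset of $\Gamma$. Put
$$
\sigma(\gamma,x):=E(o,\gamma o)-G_E(\gamma^{-1}o,x)=\lim_{q\to x}\big(E(o,\gamma q)-E(o,q)\big).
$$
Then $(\sigma,\sigma,G_E)$ is a continuous GPS system, $\norm\gamma_\sigma:=E(o,\gamma o)$ is a magnitude, and $\ell_\sigma(\gamma)=\lim_nE(o,\gamma^no)/n$ for loxodromic $\gamma$.
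\end{lemma}

\begin{proof}
The two expressions for $\sigma$ agree by invariance of $E$. The first shows that $\sigma$ is continuous. It also shows that $E(o,\gamma o)$ is a magnitude, since $G_E$ is bounded on compact subsets of $\Omega$. The second shows that $\sigma$ is a cocycle, and it gives the formula for periods on taking $q=\gamma^no$. Equation~\eqref{eqn:GPS} is the limit of the identity
$$
G_E(\gamma p,\gamma q)-G_E(p,q)=E(o,\gamma p)-E(o,p)+E(o,\gamma q)-E(o,q).
$$

For properness, take distinct loxodromic elements with $(\gamma_n^-,\gamma_n^+)\to(x,y)\in M^{(2)}$. After passing to a subsequence, $\gamma_n\to a$ and $\gamma_n^{-1}\to b$. Fixed points of $\gamma_n$ can only accumulate at $a$ and $b$. So $a\neq b$, and then $(x,y)=(b,a)$. Therefore $G_E(\gamma_n^{-1}o,\gamma_n^+)$ is bounded and $\ell_\sigma(\gamma_n)\to+\infty$.
\end{proof}

In view of this lemma, Theorem~\ref{thm:intro GPS} follows from the next result.

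\begin{theorem}\label{thm:smoothing}
There are an admissible function $D$ on $V\times V$ and $C\geq1$ such that for all $p,q,r\in V$:
\begin{enumerate}
\item $C^{-1}\dist(p,q)\leq D(p,q)\leq\dist(p,q)+1$,
\item $G_D(p,r)\geq\min\{G_D(p,q),G_D(q,r)\}-C$, and
\item $C^{-1}\gp pqo-C\leq G_D(p,q)\leq2\gp pqo+C$.
\end{enumerate}
\end{theorem}

\subsection{Packing lengths}

For $z,p,q\in V$, define
$$
w_z(p,q):=\min\big\{1,\max\{0,8\varrho_z(p,q)-1\}\big\}.
$$
By \eqref{eqn:visual}, there is an integer $R_0\geq1$ such that for every geodesic $[p,q]$:
\begin{itemize}
\item if $p\neq q$ and $z\in[p,q]$, then $w_z(p,q)=1$;
\item if $w_z(p,q)>0$, then $z$ is within $R_0$ of a vertex of $[p,q]$;
\item $\abs{w_z(p,q)-w_z(p,q')}\leq8e^{-\tau\gp q{q'}z}$ for all $q'\in V$.
\end{itemize}
Put $T:=2R_0+1$, and call a set of vertices \emph{separated} if its points are pairwise at distance at least $T$. For $Y\subset V$, define
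$$
L_Y(p,q):=\max\Big\{\sum_{z\in Z}w_z(p,q):Z\subset Y\text{ separated}\Big\},
$$
and write $G_Y$ for $G_{L_Y}$. A separated set within $R_0$ of $[p,q]$ maps injectively to nearby vertices of $[p,q]$. So $L_Y(p,q)\leq\dist(p,q)+1$. For the same reason, such a set has a uniformly bounded number of points on each sphere of $X$. This bound is what replaces bounded valence.

Call $z$ \emph{active} for $(p,q)$ if $w_z(p,q)>0$. If $Y=Y^+\sqcup Y^-$ and the active points of $Y^+$ are at distance at least $T$ from those of $Y^-$, then
\begin{equation}\label{eqn:split}
L_Y(p,q)=L_{Y^+}(p,q)+L_{Y^-}(p,q).
\end{equation}
In the rest of this section, no constant depends on $Y$.

\begin{lemma}\label{lem:Lipschitz}
There is $C_1$ with the following property. Let $m,p,q,q'\in V$, $t\geq0$ and $A\in\Rb$. If every $z\in Y$ satisfies $\dist(m,z)\geq t$ and $\gp q{q'}z\geq\dist(m,z)-A$, then
$$
\abs{L_Y(p,q)-L_Y(p,q')}\leq C_1e^{\tau(A-t)}.
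$$
\end{lemma}

\begin{proof}
Choose a maximizing set $Z$ for $L_Y(p,q)$ consisting of active points. Then
$$
L_Y(p,q)-L_Y(p,q')\leq\sum_{z\in Z}8e^{\tau(A-\dist(m,z))}.
$$
Since $Z$ has boundedly many points on each sphere about $m$, this is bounded by a geometric series. Now exchange $q$ and $q'$.
\end{proof}

The next two lemmas say that $L_Y$ is coarsely additive along geodesics, and that it forgets what lies beyond a hole in $Y$.

\begin{lemma}\label{lem:additive}
For each $K$ there is $C$ such that $\gp pqm\leq K$ implies
$$
\abs{L_Y(p,q)-L_Y(p,m)-L_Y(m,q)}\leq C.
$$
\end{lemma}

\begin{lemma}\label{lem:forget}
There is an integer $R_1$ with the following property. Suppose a geodesic ray from $o$ to $x\in M$ contains infinitely many vertices $m$ whose closed ball $B(m,R_1)$ misses $Y$. Then for all $K,\epsilon>0$ there is a neighborhood $U$ of $x$ in $\overline V$ such that
$$
\abs{G_Y(p,q)-G_Y(p',q)}<\epsilon
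$$
for all $p,p'\in U\cap V$ and all $q\in V$ with $\gp pqo\leq K$.
\end{lemma}

We postpone their proofs and first choose $Y$ at random.

\begin{lemma}\label{lem:random}
There is a random set $W\subset V$ with $\Gamma$-invariant law such that:
\begin{enumerate}
\item each closed ball of radius $R_1$ meets $W$ with probability at most $1/2$, and
\item each fixed geodesic ray almost surely meets $W$ infinitely often.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\dist(z,\Gamma o)$ the \emph{depth} of $z$. Select each integer $k\geq0$ with probability $1/(8R_1+4)$, and select each vertex $z$ with probability $1/(4\#B(z,2R_1))$, all independently. Let $W$ consist of the selected vertices, together with all vertices whose depth is selected.

A ball $B(z,R_1)$ contains at most $2R_1+1$ different depths, and it lies in $B(z',2R_1)$ for each of its points $z'$. So each kind of selection affects it with probability at most $1/4$. This proves (1).

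A ray of unbounded depth passes through infinitely many different depths. A ray of bounded depth lies in finitely many orbits of vertices, so its vertices are selected with probability bounded below. In either case, (2) follows from the second Borel--Cantelli lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smoothing}]
Let $Y:=\{z\in V:\dist(z,W)>R_1\}$, and define
$$
D(p,q):=\mathbb E\big[L_Y(p,q)\big].
$$
This function is symmetric and $\Gamma$-invariant, and it satisfies the upper bound in (1). For the lower bound, take as $Z$ those vertices of $[p,q]$ which lie in $Y$ and whose distance from $p$ is a multiple of $T$. Lemma~\ref{lem:random}(1) then gives $D(p,q)\geq\dist(p,q)/(2T)$.

Let $m_{pq}$ be a vertex within $O(\kappa)$ of all three sides of a geodesic triangle with vertices $o,p,q$. Then $\abs{m_{pq}}=\gp pqo+O(1)$. Three applications of Lemma~\ref{lem:additive} give
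\begin{equation}\label{eqn:center}
G_Y(p,q)=2L_Y(o,m_{pq})+O(1),\qquad G_D(p,q)=2D(o,m_{pq})+O(1).
\end{equation}
This proves (3). For (2), we may assume by symmetry that $\gp pqo\leq\gp qro$. Then $\gp pro\geq\gp pqo-\kappa$, so $m_{pq}$ is within bounded distance of $[o,m_{pr}]$. Lemma~\ref{lem:additive} gives $D(o,m_{pr})\geq D(o,m_{pq})-O(1)$, and (2) follows.

It remains to prove regularity. Let $(p_n,q_n)\to(x,y)\in\Omega$. Fix a ray from $o$ to $x$ if $x\in M$, and likewise for $y$. By Lemma~\ref{lem:random}(2), almost surely these rays satisfy the hypothesis of Lemma~\ref{lem:forget}. A sequence converging to a vertex is eventually constant. Changing one variable at a time, we see that $G_Y(p_n,q_n)$ is almost surely a Cauchy sequence. By \eqref{eqn:center}, it is bounded independently of $n$ and $Y$. So its expectation $G_D(p_n,q_n)$ converges, by dominated convergence.
\end{proof}

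\subsection{Proof of Lemma~\ref{lem:additive}}

Here $O(1)$ may depend on $K$. The function $h(z):=\gp zpm-\gp zqm$ is $2$-Lipschitz. By tree approximation, the active points satisfy
$$
\begin{array}{ll}
h(z)=\dist(m,z)+O(1)&\text{for the pair }(p,m),\\
h(z)=-\dist(m,z)+O(1)&\text{for the pair }(m,q),\\
\abs{h(z)}=\dist(m,z)+O(1)&\text{for the pair }(p,q).
\end{array}
$$
Put $Y^\pm:=\{z\in Y:\pm h(z)\geq T\}$. These two sets are at distance at least $T$ from each other. The active points of $Y$ outside $Y^+\cup Y^-$ lie in a ball of bounded radius about $m$, so they contribute $O(1)$ to any separated sum. By \eqref{eqn:split}, we get $L_Y=L_{Y^+}+L_{Y^-}+O(1)$ on each of the three pairs. For the same reason, $L_{Y^-}(p,m)$ and $L_{Y^+}(m,q)$ are $O(1)$.

If $z\in Y^+$, then
$$
\gp zqm=\min\{\gp zpm,\gp zqm\}\leq K+\kappa.
$$
So $\gp mqz\geq\dist(m,z)-K-\kappa$ by \eqref{eqn:base change}. Lemma~\ref{lem:Lipschitz} gives $L_{Y^+}(p,q)=L_{Y^+}(p,m)+O(1)$. Similarly $L_{Y^-}(p,q)=L_{Y^-}(m,q)+O(1)$, and the lemma follows. \qed

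\subsection{Proof of Lemma~\ref{lem:forget}}

Choose a vertex $m$ on the ray with $B(m,R_1)\cap Y=\varnothing$ and with $t:=\abs m$ large compared with $K$, $T$ and $\kappa$. Choose $U$ so small that for all $p,p'\in U\cap V$ we have $\gp p{p'}o\geq3t$ and $m$ is within $O(\kappa)$ of $[o,p]$. Fix $p,p',q$ as in the statement, and let $h(z):=\gp zpo$. This function is $1$-Lipschitz. Put
$$
Y^+:=\{z\in Y:h(z)>t\},\qquad Y^-:=Y\smallsetminus Y^+.
$$

Let $a\in\{p,p'\}$ and $b\in\{o,q\}$, so that $h(a)\geq3t$ and $h(b)\leq K$. By tree approximation, a vertex of $[a,b]$ with $\abs{h-t}\leq T+R_0$ lies within $T+R_0+O(\kappa)$ of $m$. So a point which is active for $(a,b)$ and has $\abs{h-t}\leq T$ lies within $T+2R_0+O(\kappa)$ of $m$. Take $R_1$ larger than this last quantity, which does not depend on $K$. Then no such point lies in $Y$. By \eqref{eqn:split},
$$
L_Y(a,b)=L_{Y^+}(a,b)+L_{Y^-}(a,b)
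$$
for all four pairs $(a,b)$.

If $z\in Y^+$, then $\abs z>t$, and hyperbolicity gives $\gp zqo\leq K+\kappa$. So $\gp oqz\geq\abs z-K-\kappa$ by \eqref{eqn:base change}. By Lemma~\ref{lem:Lipschitz},
$$
\abs{L_{Y^+}(a,o)-L_{Y^+}(a,q)}\leq C_1e^{\tau(K+\kappa-t)}\qquad\text{for }a\in\{p,p'\}.
$$
If $z\in Y^-$, then $\gp zpo\leq t$, and hyperbolicity gives $\gp z{p'}o\leq t+\kappa$. So $\gp p{p'}z\geq\abs z+t-\kappa$ by \eqref{eqn:base change}. By Lemma~\ref{lem:Lipschitz},
$$
\abs{L_{Y^-}(p,b)-L_{Y^-}(p',b)}\leq C_1e^{\tau(\kappa-t)}\qquad\text{for }b\in\{o,q\}.
$$
Since
$$
G_Y(p,q)-G_Y(p',q)=L_Y(p,o)-L_Y(p,q)-L_Y(p',o)+L_Y(p',q),
$$
this difference is at most $4C_1e^{\tau(K+\kappa-t)}$ in absolute value. That is less than $\epsilon$ once $t$ is large. \qed

\section{Counting for geometrically finite actions}\label{sec:counting}

In this section we prove Theorem~\ref{thm:intro counting}. Assume that $\Gamma$ is geometrically finite and that $\Lambda(\Gamma)=M$. We keep the notation of Section~\ref{sec:GPS}, and we identify $\Gamma$ with $\Gamma o$, so that $o$ is the identity element. Let $c_1,\dots,c_k$ represent the orbits of bounded parabolic points, and let $P_1,\dots,P_k$ be their stabilizers. We allow $k=0$.

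The theorem will follow from four propositions.

\begin{proposition}\label{prop:obstruction}
If $\sigma$ belongs to a continuous GPS system and $\delta_\sigma(\Gamma)<+\infty$, then every maximal parabolic subgroup has locally subexponential growth.
\end{proposition}

\begin{proposition}\label{prop:cusp}
If $P_j$ has locally subexponential growth, then there is an admissible function $E_j$ on $\Gamma\times\Gamma$ such that $\sum_{\alpha\in P_j}e^{-sE_j(o,\alpha)}<+\infty$ for all $s>0$.
\end{proposition}

\begin{proposition}\label{prop:potential}
There are loxodromic elements $\gamma_1,\gamma_2$ and an admissible function $E_0$ on $\Gamma\times\Gamma$ such that $\liminf_nE_0(o,\gamma_1^n)/n>0$ and $E_0(o,\gamma_2^n)$ is bounded.
\end{proposition}

\begin{proposition}\label{prop:finite exponent}
Let $\sigma$ be obtained from an admissible function as in Lemma~\ref{lem:admissible}. If $\delta_\sigma(P_j)<+\infty$ for all $j$, then $0<\delta_\sigma(\Gamma)<+\infty$.
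\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:intro counting}]
Clearly (3) implies (1), and Proposition~\ref{prop:obstruction} says that (1) implies (2). Assume (2). For $t\geq0$, the function
$$
E:=D+E_1+\dots+E_k+tE_0
$$
is admissible on $\Gamma\times\Gamma$ and at least $D$. So Lemma~\ref{lem:admissible} gives a continuous GPS system $(\sigma,\sigma,G_E)$.

By Proposition~\ref{prop:cusp}, we have $\delta_\sigma(P_j)=0$ for all $j$. The same holds for conjugates of $P_j$, since multiplication by a fixed element changes magnitudes by a bounded amount. By Proposition~\ref{prop:finite exponent}, we have $0<\delta_\sigma(\Gamma)<+\infty$.

The period $\ell_\sigma(\gamma_2)$ is positive and independent of $t$, while $\ell_\sigma(\gamma_1)$ is a non-constant affine function of $t$. Choose $t$ so that their ratio is irrational. This proves (3). The final assertion of the theorem is then Theorem~\ref{thm:BCZZ}.
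\end{proof}

\subsection{Proof of Proposition~\ref{prop:obstruction}}

Let $P$ be a maximal parabolic subgroup with fixed point $c$. The map $\alpha\mapsto\sigma(\alpha,c)$ is a homomorphism on $P$. It vanishes on parabolic elements and on elements of finite order, so it is zero.

Fix $x\neq c$, and put $f(\alpha):=\sigma(\alpha,x)$. Since $P$ accumulates only at $c$, the difference $f(\alpha)-\norm\alpha_\sigma$ is bounded on $P$. For fixed $\beta\in P$,
$$
f(\beta\alpha)-f(\alpha)=\sigma(\beta,\alpha x)\longrightarrow\sigma(\beta,c)=0\qquad\text{as }\alpha\to\infty\text{ in }P.
$$
Let $H\subset P$ be finitely generated, with word length $\abs\cdot_H$, and let $\epsilon>0$. Along a geodesic word in $H$, all but a bounded number of the increments of $f$ are at most $\epsilon$. So $\norm\alpha_\sigma\leq\epsilon\abs\alpha_H+C_\epsilon$ on $H$. It follows that the exponential growth rate of $H$ is at most $\epsilon\,\delta_\sigma(\Gamma)$. Since $\epsilon$ is arbitrary, this rate is zero. \qed

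\subsection{Summing local contributions}

The next two proofs use the following criterion for regularity.

\begin{lemma}\label{lem:sum}
Let $(e_g)_{g\in I}$ be regular functions on $\Gamma\times\Gamma$, indexed by a subset $I\subset\Gamma$. Suppose there are $C,r>0$ such that whenever $g\in I$, $p,q\in\Gamma$ and $\varrho_g(o,q)<r$:
\begin{enumerate}
\item $e_g(p,q)=0$ if also $\varrho_g(o,p)<r$, and
\item $\abs{e_g(p,q)-e_g(p,o)}\leq C\varrho_g(o,q)$.
\end{enumerate}
Then $\sum_{g\in I}e_g$ is a finite sum at each pair, and it is regular.
\end{lemma}

\begin{proof}
For fixed $p$ we have $\varrho_g(o,p)\to0$ as $g\to\infty$. So the sum is finite by (1). It suffices to show that $\sum_gG_{e_g}$ converges uniformly on each set $\{\gp pqo\leq K\}$.

For such a pair and $g\in I$, one of $\gp pgo$ and $\gp qgo$ is at most $K+\kappa$. Suppose it is the second. By \eqref{eqn:base change} and \eqref{eqn:visual},
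$$
\varrho_g(o,q)\leq e^{\tau(K+\kappa-\abs g)},
$$
which is less than $r$ when $\abs g$ is large. Then $e_g(o,q)=0$, and (2) gives $\abs{G_{e_g}(p,q)}\leq Ce^{\tau(K+\kappa-\abs g)}$. By (1), this term vanishes unless $\varrho_g(o,p)\geq r$. That forces $g$ to lie within bounded distance of $[o,p]$.

Balls of a given radius in $X$ contain a uniformly bounded number of points of $\Gamma o$. So only boundedly many such $g$ have a given value of $\abs g$. The same argument applies with $p$ and $q$ exchanged. The terms with $\abs g\geq n$ therefore contribute $O(e^{-\tau n})$, uniformly in $(p,q)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cusp}}

Write $P:=P_j$ and $c:=c_j$. We first choose the cost of an excursion into the cusp.

\begin{lemma}\label{lem:Phi}
There is $\Phi\colon P\to[0,\infty)$ such that:
\begin{enumerate}
\item $\Phi(\alpha^{-1})=\Phi(\alpha)$,
\item $\Phi(\alpha\beta)-\Phi(\alpha)\to0$ as $\alpha\to\infty$, for each $\beta\in P$, and
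\item $\sum_{\alpha\in P}e^{-s\Phi(\alpha)}<+\infty$ for all $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enumerate $P=\{\beta_1,\beta_2,\dots\}$. Give $\beta_n^{\pm1}$ a weight $\lambda_n\geq1$, to be chosen inductively. Let $\abs\cdot_n$ be the resulting word length on $H_n:=\langle\beta_1,\dots,\beta_n\rangle$. By hypothesis, $Z_n(s):=\sum_{\alpha\in H_n}e^{-s\abs\alpha_n}$ is finite for all $s>0$. By dominated convergence, $Z_{n+1}(s)\to Z_n(s)$ as $\lambda_{n+1}\to\infty$. Choose $\lambda_{n+1}$ so that
$$
Z_{n+1}(1/m)\leq Z_n(1/m)+2^{-n}\qquad\text{for all }m\leq n.
$$
By monotone convergence, the length $\abs\alpha_P:=\inf_n\abs\alpha_n$ satisfies $\sum_{\alpha\in P}e^{-s\abs\alpha_P}<+\infty$ for all $s>0$. Hence
$$
u(t):=\log\#\{\alpha:\abs\alpha_P\leq t+1\}+2\log(t+2)
$$
is $o(t)$ as $t\to\infty$.

Let $\phi$ be the least concave majorant of $\sqrt{tu(t)}$ on $[0,\infty)$. It is non-decreasing, and $\phi(t)/t\to0$ while $\phi(t)/u(t)\to\infty$. Put $\Phi(\alpha):=\phi(\abs\alpha_P)$. Property (1) is clear. Property (2) holds because $0\leq\phi(t+a)-\phi(t)\leq a\phi(t)/t$ for $a\geq0$. Property (3) holds because, for large $n$, the elements with $n\leq\abs\alpha_P\leq n+1$ contribute at most $(n+2)^{-2}$.
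\end{proof}

The group $P$ acts properly and cocompactly on $\overline\Gamma\smallsetminus\{c\}$, by maps which are bi-Lipschitz for $\varrho_o$. Dividing a Lipschitz bump function by the sum of its translates, we obtain a $\varrho_o$-Lipschitz function $\theta\colon\overline\Gamma\to[0,1]$ with $c\notin\supp\theta$ and
$$
\sum_{\alpha\in P}\theta(\alpha^{-1}p)=1\qquad\text{for all }p\neq c.
$$
Choose $r>0$ so that the closed $r$-neighborhood $Q$ of $\supp\theta$ misses $c$. Let $F$ be the finite symmetric set $\{\alpha\in P:\alpha Q\cap Q\neq\varnothing\}$. Changing finitely many values of $\Phi$, we may assume that $\Phi=0$ on $F^2$.

For each coset $H\in\Gamma/P$, define
$$
e_H(p,q):=\sum_{a,b\in H}\theta(a^{-1}p)\,\theta(b^{-1}q)\,\Phi(a^{-1}b),
$$
and put $E_j:=\sum_He_H$. This function is symmetric and $\Gamma$-invariant. Choose $g_H\in H$ with $\theta(g_H^{-1}o)>0$. We check that Lemma~\ref{lem:sum} applies to the functions $e_H$, indexed by the elements $g_H$.

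First, $e_H$ is regular. Indeed, it extends continuously to $(\overline\Gamma\smallsetminus\{g_Hc\})^2$. Suppose $p\to g_Hc$ while $q$ stays away from $g_Hc$. Then the elements $a$ occurring in $e_H(p,o)$ and $e_H(p,q)$ leave every finite set, while the elements $b$ stay in a finite set. So $e_H(p,o)-e_H(p,q)\to0$ by Lemma~\ref{lem:Phi}(2). Together with symmetry, this shows that $G_{e_H}$ extends continuously to $\Omega$.

Next suppose $\varrho_{g_H}(o,q)<r$. Then $g_H^{-1}q\in Q$, so every $b\in H$ with $\theta(b^{-1}q)>0$ lies in $g_HF$. Since $\Phi=0$ on $F^2$, this gives hypothesis (1) of Lemma~\ref{lem:sum}. The weights $\theta(b^{-1}q)$ and $\theta(b^{-1}o)$ each sum to $1$, so $e_H(p,q)-e_H(p,o)$ equals
$$
\sum_{b\in g_HF}\big(\theta(b^{-1}q)-\theta(b^{-1}o)\big)\sum_{a\in H}\theta(a^{-1}p)\big(\Phi(a^{-1}b)-\Phi(a^{-1}g_H)\big).
$$
The inner sum is uniformly bounded, by Lemma~\ref{lem:Phi}(2) and finiteness of $F$. The first factor is $O(\varrho_b(o,q))=O(\varrho_{g_H}(o,q))$. This gives hypothesis (2). Hence $E_j$ is admissible.

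Finally, for $\alpha\in P$,
$$
E_j(o,\alpha)\geq e_P(o,\alpha)=\sum_{a,b\in P}\theta(a^{-1})\,\theta(b^{-1})\,\Phi(a^{-1}\alpha b)\geq\Phi(\alpha)-O(1),
$$
by Lemma~\ref{lem:Phi}(1) and (2). The proposition now follows from Lemma~\ref{lem:Phi}(3). \qed

\subsection{Proof of Proposition~\ref{prop:potential}}

Fix a loxodromic element $\gamma_2$. It translates along a quasi-geodesic in $X$, and only finitely many translates of this quasi-geodesic meet a given ball. So the set $\mathcal O$ of translates of $(\gamma_2^-,\gamma_2^+)$ and $(\gamma_2^+,\gamma_2^-)$ is closed and discrete in $M^{(2)}$. Since $M$ is perfect and pairs of loxodromic fixed points are dense, there is a loxodromic element $\gamma_1$ with $(\gamma_1^-,\gamma_1^+)\notin\mathcal O$.

Choose a symmetric Lipschitz function $\psi\colon\overline\Gamma\times\overline\Gamma\to[0,1]$ which is positive at $(\gamma_1^-,\gamma_1^+)$ and whose support misses $\mathcal O$ and the diagonal. Put
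$$
E_0(p,q):=\sum_{g\in\Gamma}\psi(g^{-1}p,g^{-1}q).
$$
Lemma~\ref{lem:sum} applies with $r$ small, so $E_0$ is admissible.

The terms with $g=\gamma_1^i$ and $0\leq i\leq n$ show that $E_0(o,\gamma_1^n)$ grows at least linearly. A term of $E_0(o,\gamma_2^n)$ can be non-zero only if $g$ is within bounded distance of $[o,\gamma_2^n]$. Then $g=\gamma_2^if$, where $0\leq i\leq n$ and $f$ lies in a fixed finite set. The term equals $\psi(f^{-1}\gamma_2^{-i},f^{-1}\gamma_2^{n-i})$, which vanishes when both $i$ and $n-i$ are large. So $E_0(o,\gamma_2^n)$ is bounded. \qed

\subsection{Proof of Proposition~\ref{prop:finite exponent}}

Let $E$ be the admissible function. Write $G:=G_E$ and $\norm\gamma:=E(o,\gamma)$. By invariance,
\begin{equation}\label{eqn:product}
\norm{u\gamma'}=\norm u+\norm{\gamma'}-G(u^{-1},\gamma').
\end{equation}
For fixed $u$, the last term is bounded. So on any finitely generated subgroup, the magnitude grows at most linearly in the word length. As $\Gamma$ contains a non-abelian free group, we get $\delta_\sigma(\Gamma)>0$.

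For the upper bound, we show that any element close to $M$ can be shortened.

Suppose $x\in M$ is conical. Choose distinct $u_n\in\Gamma$ with $u_n^{-1}\to b$ and $u_n^{-1}x\to a\neq b$. Then $G(u_n^{-1},u_n^{-1}x)$ is bounded while $\norm{u_n}\to\infty$. Fix $u=u_n$ with $\norm u>G(u^{-1},u^{-1}x)+1$. By \eqref{eqn:product} and continuity of $G$, every $\gamma$ in some neighborhood of $x$ can be written as
$$
\gamma=u\gamma'\qquad\text{with}\quad\norm{\gamma'}\leq\norm\gamma-1.
$$

Suppose instead that $x=gc_j$. Fix a compact set $Q_j\subset\overline\Gamma\smallsetminus\{c_j\}$ whose translates under $P_j$ cover $\overline\Gamma\smallsetminus\{c_j\}$. Write $\gamma=g\alpha\gamma'$ with $\alpha\in P_j$ and $\gamma'\in Q_j$. As $\gamma\to x$, we have $\alpha\to\infty$ and $(g\alpha)^{-1}\to c_j$. So $G((g\alpha)^{-1},\gamma')$ stays bounded, and \eqref{eqn:product} gives $\norm\gamma\geq\norm\alpha+\norm{\gamma'}-O(1)$. Hence every $\gamma$ in some neighborhood of $x$ can be written as
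$$
\gamma=g\alpha\gamma'\qquad\text{with}\quad\norm{\gamma'}\leq\norm\gamma-1-\tfrac12\norm\alpha.
$$

Finitely many of these neighborhoods cover $M$, and hence they cover $\Gamma$ outside a finite set $F_0$. They define an alphabet, consisting of finitely many letters $u$ of cost $1$ and finitely many families of letters $g\alpha$, $\alpha\in P_j$, of cost $1+\frac12\norm\alpha$. Magnitudes are non-negative, so repeated shortening terminates. It writes each $\gamma$ as a word in this alphabet, of total cost at most $\norm\gamma$, followed by an element of $F_0$. Let $Z(s)$ be the sum of $e^{-s\cdot\mathrm{cost}}$ over all letters. Then
$$
\sum_{\gamma\in\Gamma}e^{-s\norm\gamma}\leq\#F_0\sum_{n\geq0}Z(s)^n.
$$
Since every $\delta_\sigma(P_j)$ is finite, we have $Z(s)<1$ for large $s$. Hence $\delta_\sigma(\Gamma)<+\infty$. \qed

\end{document}
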